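# A phase transition for strong solutions of SDEs with rough random drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when $dX=b(X)\,dt+dB$ is pathwise unique. Here $B$ is a Brownian or fractional Brownian motion, and $b$ is a typical sample of a time-independent self-similar random field that is too rough for the classical strong theory. The answer is the sign of one eigenvalue. Divergence-free fields always give nonuniqueness, from every starting point. For isotropic fields there is an explicit critical curve, and sufficiently compressible drifts in dimensions two and three remain strongly well posed below the classical threshold. The results solve two problems posed by Hess-Childs and Rowan. They also show that the Catellier–Gubinelli condition is sharp for autonomous drifts, for every Hurst index.

## 1. Results

We study
$$dX_t=b(X_t)\,dt+dB_t,\qquad X_0=x\in\mathbb R^d,\tag{1.1}$$
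where $B$ is a fractional Brownian motion (fBm) with Hurst index $H\in(0,1)$. Write $C^\alpha=B^\alpha_{\infty,\infty}$ and $C^{\gamma-}=\bigcap_{\alpha<\gamma}C^\alpha$.

### 1.1 Previous work

Equation (1.1) has a unique strong solution if $b\in C^\alpha$ with $\alpha>1-\frac1{2H}$ [CG, GG]. For $H=\frac12$, bounded $b$ suffices [Z, V]. Weak solutions exist for $\alpha>\frac12-\frac1{2H}$ [GG], and are unique in law in that range if $H\le\frac12$ [FIR, BM].

Hess-Childs and Rowan [HR] showed that pathwise uniqueness can fail for every $\alpha<1-\frac1{2H}$ when $H\ge\frac12$. Their drifts are specially designed, depend on time, and are smooth for $t>0$. The same is true of the later $L^\infty_tL^d_x$ example of Luo and Zhao [LZ]. Two of the problems left open in [HR] are:

* pathwise nonuniqueness for $H<\frac12$;
* the "much more ambitious problem" of pathwise nonuniqueness, in the presence of weak uniqueness, for the generic autonomous fields of Armstrong, Bou-Rabee and Kuusi [ABK].

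In dimension one there are counterexamples [Ba] and positive results below the threshold [HLM, BM]. Random autonomous fields without noise are treated in [CHR].

### 1.2 The drifts

Fix a regularity exponent $\gamma$ and set
$$h=\gamma+\frac1{2H},\qquad p=2-2h .$$
The classical strong theory covers $h>1$. We assume $0<h<1$.

Let $\beta_0$ be a centered stationary random vector field on $\mathbb R^d$ with the following properties.

* It has finite range of dependence, and its $W^{1,\infty}$ norm on the unit ball has all moments.
* The covariance matrix of $\beta_0(0)$ is invertible.
* For some integer $m\ge0$ with $m>-\gamma$, we have $\beta_0=\sum_{|\nu|=m}\partial^\nu J_\nu$, where $(J_\nu)$ is stationary and its supremum on the unit ball has all moments. This is automatic if $\gamma>0$.

Let $\beta_n$, $n\ge0$, be independent, with the law of $3^{-\gamma n}\beta_0(3^n\cdot)$. Their sum is almost surely a tempered distribution that is locally in $C^{\gamma-}$; see (3.1).

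We call $b\in C^{\gamma-}(\mathbb R^d)$ *admissible on an open set $U$* if $b-\sum_{n\ge0}\beta_n$ is locally Lipschitz on $U$. Thus the large scales are arbitrary, and the field may be cut off outside $U$. We consider two cases.

* **(A)** $H\in(0,1)$ and $h\in(\frac12,1)$. This is the whole open range between the weak and strong thresholds above.
* **(B)** $H=\frac12$ and $h\in(0,1)$, and either $b=\nabla V$, or $b_i=\sum_j\partial_j\mathbf k_{ji}$ with $\mathbf k$ antisymmetric. Here $V,\mathbf k\in C^{h-}(\mathbb R^d)$.

In both cases weak solutions exist, in the standard senses recalled in Section 2.

### 1.3 The criterion

Let $\Sigma_0$ be the spectral density of $\beta_0$, so that its covariance is $\int e^{ik\cdot x}\Sigma_0(k)\,dk$. Define
$$\Sigma(k)=\sum_{n\in\mathbb Z}3^{-(2\gamma+d)n}\Sigma_0(3^{-n}k),\qquad D(z)=c_H\int(1-\cos k\cdot z)\,|k|^{-1/H}\Sigma(k)\,dk,$$
where $c_H=4\int_0^\infty e^{-w^{2H}/2}dw$. Since $\int(|k|^2+|k|^{-2m})\operatorname{tr}\Sigma_0<\infty$,
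$$\int_{1\le\lambda|k|\le3}\operatorname{tr}\Sigma(k)\,dk\le C\lambda^{2\gamma}\qquad(\lambda>0).\tag{1.2}$$
Hence $D$ is finite, real, symmetric and even, and $D(3z)=3^{2h}D(z)$. It is positive definite for $z\ne0$. By Cauchy–Schwarz, $|D(z)-D(z')|\le C|z+z'|^h|z-z'|^h$. Put
$$\mathcal A=\tfrac12\sum_{i,j}D_{ij}(z)\partial_i\partial_j .$$

Say that a function $f$ has *degree* $s$ if it is even and $f(3z)=3^sf(z)$. The operator $u\mapsto|z|^{p-s}\mathcal A(|z|^su)$ is uniformly elliptic with Hölder coefficients on the compact connected manifold $(\mathbb R^d\setminus\{0\})/\{\pm3^n\}$. By the Krein–Rutman theorem and Schauder theory, there is a unique $\Lambda_s\in\mathbb R$ for which
$$\mathcal Af_s=\Lambda_s|z|^{-p}f_s$$
has a positive solution $f_s\in C^{2,h}_{\rm loc}(\mathbb R^d\setminus\{0\})$ of degree $s$. Set $\Lambda=\Lambda_p$ and $f=f_p$. The number $\Lambda$ is deterministic, and $f\asymp|z|^p$.

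**Theorem 1.** For almost every $(\beta_n)$, the following holds for every open $U$, every $b$ that is admissible on $U$ and satisfies (A) or (B), and every $x\in U$.

1. If $\Lambda\le0$, any two solutions of (1.1) with the same noise agree until they leave $U$. Up to that time the solution is strong.
2. If $\Lambda>0$, there are two solutions $X,X'$ with the same noise such that
$$\lim_{K\to\infty}\ \liminf_{t\downarrow0}\ P\Big(K^{-1}t^{1/p}\le\sup_{s\le t}|X_s-X_s'|\le Kt^{1/p}\Big)=1.\tag{1.3}$$
In particular, almost surely they differ on every interval $[0,t]$. If $H\le\frac12$, the weak solution is unique in law and there is no strong solution on any such interval.

**Theorem 2.**

1. If $\nabla\cdot\beta_0=0$, then $\Lambda>0$.
2. Suppose that $\Sigma(k)=|k|^{-d-2\gamma}\Pi(k/|k|)$, where
$$\Pi(\omega)=\wp\,\omega\omega^T+\tfrac{1-\wp}{d-1}(I-\omega\omega^T),\qquad \wp\in[0,1].$$
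(If $d=1$, take $\Pi=\wp=1$.) Then pathwise uniqueness holds if and only if
$$\boxed{\,4h^2\wp\ge d\,}.$$
This applies to the centered Gaussian field with spectral density $\Sigma\,\mathbf 1_{|k|\ge1}$, cut off outside any bounded $U$.

For example, take Brownian motion in an isotropic Gaussian potential with Hurst index $h$, so that $\wp=1$. It is a strong solution exactly when $h\ge\sqrt d/2$. For $d=2,3$ this gives strong well-posedness for drifts of negative regularity, including at the critical value.

**Corollary 3.** Let $d\ge2$.

1. For almost every field in the class (J1)–(J4) of [ABK], at any positive molecular diffusivity, the SDE is weakly unique and has no strong solution from any starting point. (The stream matrix is cut off outside an arbitrarily large ball containing that point.)
2. Let $H\in(0,1)$ and $\alpha<1-\frac1{2H}$. There is an autonomous, compactly supported, divergence-free $b\in C^\alpha$ for which pathwise uniqueness fails from every point of the unit ball. For $H\le\frac12$ the equation is weakly unique and has no strong solution from these points.
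3. For every $\alpha\in(0,1)$ there is $\sigma\in C^\alpha(\mathbb R^d;\mathbb R^{d\times d})$, uniformly as close to $I$ as desired, such that $dY=\sigma(Y)\,dW$ has no strong solution from any point of some ball.

### 1.4 Method

The component of $b$ at scale $\lambda$ has size $\lambda^\gamma$, and the noise refreshes it in time $\lambda^{1/H}$. It should therefore act like a white-in-time field of size $\lambda^h$. Proposition 8 makes this precise: the difference of two nearby solutions is governed by $\mathcal A$, with a power saving in the error.

The operator $\mathcal A$ is the two-point generator of a Kraichnan flow. For that white-in-time model the threshold $\wp=d/(4h^2)$ is known [GV, EV, LR]. What is new is that it decides strong solvability in a fixed, time-independent environment.

Averaging the increments of a rough coefficient along the path goes back to Barlow [Ba]. We also use the Zvonkin transform, a paracontrolled expansion [GIP], Yamada–Watanabe test functions [YW], and conditioning arguments from stochastic sewing [L, Ge].

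We do not treat $h=1$ or path-by-path uniqueness. For $H>\frac12$ we prove the pathwise dichotomy, but do not exclude strong solutions when $\Lambda>0$.

## 2. Solutions and a priori bounds

The symbols $P$, $E$ and $\|\cdot\|_q$ refer to the noise, with $b$ fixed and $q\ge2$. We write $E_s=E[\,\cdot\,|\mathcal F_s]$ and $\phi=X-B$. The Gaussian density with covariance $tI$ is $\Gamma_t$.

Let $b=\sum_\lambda b_\lambda$, $\lambda\in\{1,\frac12,\frac14,\dots\}$, be a Littlewood–Paley decomposition with radial multipliers. For $\lambda<1$ the block $b_\lambda$ has frequencies $|k|\asymp1/\lambda$. For every $\varepsilon>0$,
$$\|\nabla^ib_\lambda\|_\infty\le C\lambda^{\gamma-i-\varepsilon}.$$
Put $b^\ell=\sum_{\lambda\ge\ell}b_\lambda$, so that $b^0=b$.

### 2.1 The noise

As usual, solutions are adapted to a filtration in which the Brownian motion of the Volterra representation of $B$ is a Brownian motion. Extend $B$ to negative times, conditionally independently of everything else given $B$, and add this past to $\mathcal F_0$. The two-sided Brownian motion $W$ of the Mandelbrot–van Ness representation then has increments after time $t$ independent of $\mathcal F_t$.

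For a bounded stopping time $S$,
$$B_{S+t}-B_S=c\int_0^t(t-s)^{H-\frac12}dW_{S+s}+\mu_t,\qquad \dot\mu_t=c'\int_0^\infty(t+v)^{H-\frac52}(W_S-W_{S-v})\,dv .$$
The memory term $\mu$ is $\mathcal F_S$-measurable, and
$$|\dot\mu_t|\le C\mathcal M_S\,t^{H-1}(1+|\log t|),\qquad \mathcal M_s:=\sup_{v>0}\frac{|W_s-W_{s-v}|}{v^{1/2}(1+|\log v|)}.\tag{2.1}$$
The process $\mathcal M$ is adapted and continuous.

Put $t_\lambda=\lambda^{1/H-\varepsilon}$, with $\varepsilon>0$ as small as needed. Given $\mathcal F_s$, the variable $B_u$ is Gaussian with covariance $c(u-s)^{2H}I$. Suppose that $g$ has frequencies $|k|\asymp1/\lambda$, that $y$ is $\mathcal F_s$-measurable, and that $u-s\ge t_\lambda$. Then
$$|E_s\,g(y+B_u)|\le C_N\lambda^N\|g\|_\infty\quad\text{for all }N.\tag{2.2}$$

For bounded adapted $v$ and $l>0$, we have
$$\Big\|\int_s^tv_u\,du\Big\|_q\le C\sqrt{l(t-s)}\,\sup_u\|v_u\|_q+\int_{(s+l)\wedge t}^t\|E_{u-l}v_u\|_q\,du.\tag{2.3}$$
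To see this, bound the part over $[s,s+l]$ trivially, and integrate $v_u-E_{u-l}v_u$ over the following intervals of length $l$. The even terms are martingale differences, and so are the odd terms. Burkholder's inequality gives (2.3).

### 2.2 Case (A)

If $\gamma>0$, then (1.1) is an ordinary integral equation. If $\gamma\le0$, a solution is a continuous adapted $X$ such that, on bounded time intervals:

* $\int_0^tb^\ell(X_u)\,du\to\phi_t-\phi_0$ uniformly in probability as $\ell\to0$;
* $\|\phi_t-\phi_s\|_q\le C_q|t-s|^{(1+H)/2}$ for all $q$.

By (2.6) below, other smooth approximations of $b$ give the same limit. So this is the class $\mathcal V(\frac{1+H}2)$ of Butkovsky and Mytnik. They prove [BM] that if $H\le\frac12$ and $b\in C^\alpha$ with $\alpha>\frac12-\frac1{2H}$, then this class contains a unique weak solution $(X,B)$, and it is the limit in law of the smoothed equations.

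**Lemma 4.** Uniformly in $\ell\ge0$, solutions with drift $b^\ell$ satisfy, for $0\le t-s\le1$,
$$\|\phi_t-\phi_s\|_q\le C(t-s)^{(1+H)/2},\qquad\|\phi_t-E_s\phi_t\|_q\le C(t-s)^{1+\gamma H-\varepsilon}.\tag{2.4}$$
These bounds hold conditionally on $\mathcal F_s$ with deterministic constants, also after shifting time by a bounded stopping time.

*Proof.* If $\gamma>0$, then $\phi$ is Lipschitz, so $\|X_u-E_sX_u\|_q\le C(u-s)^H$. Comparing $\int_s^tb^\ell(X_u)\,du$ with $\int_s^tb^\ell(E_sX_u)\,du$ gives the claim.

Let $\gamma\le0$. For later use, when $\ell>0$ we allow $\phi$ to contain an extra adapted step process $j$ of total variation at most $1$. Write $|j|_{s,t}$ for its variation on $(s,t]$. Fix $\alpha\in(\frac12-\frac1{2H},\gamma)$, so that $H(1-\alpha)<\frac{1+H}2<1+\alpha H$.

Work conditionally on the past at the initial stopping time. For $\nu\in(H(1-\alpha),1+\alpha H)$, let $N$ be the least constant such that
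$$\big\|(|\phi_t-\phi_s|-2|j|_{s,t})_+\big\|_q\le NL^\nu\qquad\text{whenever }L=t-s\le L_0 .$$
It is almost surely finite for $\nu<\frac{1+H}2$. This is trivial if $\ell>0$, and follows from Kolmogorov's criterion if $\ell=0$.

Let $g$ be smooth with $\|g\|_{C^\alpha}\le1$. A block with $t_\lambda\ge L$ contributes at most $CL\lambda^\alpha$ to $\int_s^tg(X_u)\,du$. For the other blocks, replace $g_\lambda(X_u)$ by $g_\lambda(\phi_{u-t_\lambda}+B_u)$ when $u\ge s+t_\lambda$. By (2.2) and (2.3), the modified integral has norm at most $C\lambda^\alpha\sqrt{t_\lambda L}+C\lambda L$. The replacement costs at most $C\lambda^{\alpha-1}t_\lambda|j|_{s,t}$, plus a term of norm at most $C\lambda^{\alpha-1}NLt_\lambda^\nu$.

The sums over $\lambda$ converge because $\nu>H(1-\alpha)$. With $c=\frac12(1+H(\alpha-1))>0$ we get
$$\Big|\int_s^tg(X_u)\,du\Big|\le CL^c|j|_{s,t}+R,\qquad\|R\|_q\le CL^{1+\alpha H-\varepsilon}+CNL^{\nu+c}.\tag{2.5}$$
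Apply this to $b^\ell$, using Fatou's lemma if $\ell=0$. For small $L_0$ it gives $N\le C+N/2$, so $N\le 2C$. Repeated use of (2.5) raises $\nu$ to any value below $1+\alpha H$. This proves (2.4). ∎

By (2.5) and Kolmogorov's criterion we also have, for $\gamma\le0$ and with jumps allowed,
$$\Big\|\sup_{t\le T}\Big|\int_0^tg(X_u)\,du\Big|\Big\|_q\le C_T\|g\|_{C^\alpha}.\tag{2.6}$$

### 2.3 Case (B)

We can write
$$\mathcal L^\ell:=\tfrac12\Delta+b^\ell\cdot\nabla=\frac1{2\varrho}\nabla\cdot\mathbf a\nabla,$$
where $(\mathbf a,\varrho)$ is $(I+2\mathbf k^\ell,1)$ or $(e^{2V^\ell}I,e^{2V^\ell})$. These coefficients are elliptic and bounded in every $C^\alpha$, $\alpha<h$, uniformly in $\ell\ge0$.

**Lemma 5.** For large $N$ there are maps $\Phi^\ell=\mathrm{id}+u^\ell$ with $\mathcal L^\ell\Phi^\ell=N^2u^\ell$ and $|\nabla u^\ell|\le\frac12$. The $u^\ell$ are bounded in $C^{1,\alpha}$ for every $\alpha<h$, and $\Phi^\ell\to\Phi^0$ in $C^1_{\rm loc}$.

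*Proof.* For $\tilde u(y)=Nu(y/N)$ the equation reads
$$\nabla\cdot\tilde{\mathbf a}\nabla\tilde u_i-2\tilde\varrho\,\tilde u_i=-\nabla\cdot\big((\tilde{\mathbf a}-\tilde{\mathbf a}(y_0))e_i\big),$$
where $y_0$ is arbitrary and $[\tilde{\mathbf a}]_\alpha\le CN^{-\alpha}$. Apply Lax–Milgram with weight $e^{-c|y-y_0|}$, $c$ small. This gives a unique solution, whose $L^2$ norm on $B_2(y_0)$ is at most $CN^{-\alpha}$. Interior Schauder estimates [GT, §8.11] give $\|\tilde u\|_{C^{1,\alpha}}\le CN^{-\alpha}$. Convergence follows from compactness and uniqueness. ∎

As in [FIR], a solution is a continuous adapted $X$ satisfying the transformed equation
$$d\Phi^\ell(X)=N^2u^\ell(X)\,dt+\nabla\Phi^\ell(X)\,dB\tag{2.7}$$
with $\ell=0$. For $\ell>0$, equation (2.7) is equivalent to (1.1) with drift $b^\ell$.

As an equation for $\Phi^\ell(X)$, (2.7) is uniformly elliptic with bounded Hölder coefficients. By [SV], the law of $(X,B)$ is unique and is the limit of the laws for $\ell>0$. In particular, the definitions in (A) and (B) agree when both apply.

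Taylor expansion of $\Phi^\ell$ in (2.7) gives $\|\phi_t-\phi_s\|_q\le C(t-s)^{(1+\alpha)/2}$. So in both cases there is $c_0>0$ such that, conditionally on $\mathcal F_s$,
$$\|\phi_t-\phi_s\|_q\le C(t-s)^{H+c_0}.\tag{2.8}$$

### 2.4 Compactness

In case (A) set $\Phi^\ell=\mathrm{id}$.

**Lemma 6.** Let $X^\ell,X'^\ell$ start at $x$ and solve the equation with drift $b^\ell$ and the same noise, except that $\Phi^\ell(X'^\ell)$ receives finitely many adapted jumps with running sum $j^\ell$. Assume that, as $\ell\to0$:

* in case (A), the total variation of $j^\ell$ is at most a deterministic $o(1)$;
* in case (B), $\sup_t|j_t^\ell|\to0$ in probability.

Then a subsequence converges in law, locally uniformly in time, to two solutions of (1.1) with the same noise.

*Proof.* Include the Volterra Brownian motion in the family. Independence of its increments from the joint past passes to the limit.

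In case (B), the claim is the usual stability of Itô equations whose bounded continuous coefficients converge locally uniformly. In case (A) with $\gamma>0$, it follows from the uniform convergence $b^\ell\to b$.

If $\gamma\le0$, then (2.5) gives tightness, and gives the required moment bound for the limit. Apply (2.6) to $b^\ell-b^{\ell'}$, let $\ell\to0$, and then let $\ell'\to0$. This identifies the drift of the limit. ∎

## 3. Spatial averaging

The following lemma is the only property of the random environment that we use, apart from its regularity.

Fix real Schwartz vector fields $\Psi,\Psi'$ whose Fourier transforms are compactly supported away from $0$. Put $\Psi_\lambda=\lambda^{-d}\Psi(\cdot/\lambda)$. For dyadic $\lambda,\lambda'$, define the scalar functions
$$g=\Psi_\lambda*b,\qquad g'=\Psi'_{\lambda'}*b,\qquad R(y)=\int e^{ik\cdot y}\,\hat\Psi(\lambda k)^T\,\Sigma(k)\,\overline{\hat\Psi'(\lambda'k)}\,dk .$$
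Only finitely many pairs $\Psi,\Psi'$ will be needed.

**Lemma 7.** For $\theta\in(0,\frac14)$ there is $\kappa>0$ such that the following holds almost surely. For every admissible $b$, every compact $\mathcal K\subset U$ and all small $r$,
$$\Big|\int g(x+y)\,g'(x'+y)\,\Gamma_t(y)\,dy-R(x-x')\Big|\le r^{2\gamma+\kappa}$$
whenever $\lambda,\lambda'\in[r^{1+\kappa},r^{1-\kappa}]$, $x\in\mathcal K$, $|x-x'|\le r^{1-\kappa}$ and $t\in[r^{2-\theta},r]$.

*Proof.* Replacing $b$ by $\sum_{n\ge0}\beta_n$ changes $g$ by $O(\lambda)$ near $\mathcal K$, and similarly for $g'$. This is acceptable because $\gamma<1$. Away from $\mathcal K$ both versions grow polynomially in $|y|$ and $1/r$, so the Gaussian tail is negligible.

Introduce independent $\beta_n$ for $n<0$ as well. Use either the Lipschitz bound on $\beta_n$ or $m$ integrations by parts. In $L^q$ of the environment this gives
$$\|\Psi_\lambda*\beta_n(x)\|_{L^q}\le C_q\lambda^\gamma\min\{(3^n\lambda)^{1-\gamma},(3^n\lambda)^{-m-\gamma}\}.\tag{3.1}$$
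The function $R$ is the covariance of the two filtered fields when all $n\in\mathbb Z$ are included.

Let $\rho=r^{1-\theta/4}$ and $\kappa<\theta/8$. Discard the $\beta_n$ with $3^{-n}>\rho$, and cut off the kernels smoothly at distance $\rho$. By (3.1), this changes $g$ in $L^q$ by at most $C_q\lambda^\gamma(\lambda/\rho)^{1-\gamma}$. The analogous bounds hold for $g'$ and for the fields defining $R$.

The truncated product is stationary in $y$, with range of dependence $C\rho$. Split space into cubes of side comparable to $\rho$, grouped into $2^d$ families of independent cubes. By the Marcinkiewicz–Zygmund inequality, the centered integral has $L^q$ norm at most $C_q(\lambda\lambda')^\gamma(\rho/\sqrt t)^{d/2}$.

The total error therefore has $L^q$ norm at most $C_qr^{2\gamma+c\theta-C\kappa}$. For small $\kappa$, independent of $q$, this is at most $C_qr^{2\gamma+3\kappa}$.

Now apply Markov's inequality with large $q$, and Borel–Cantelli. Do this along dyadic $r$, on polynomially fine nets in slightly enlarged parameter ranges, with $x$ in balls of integer radius. The derivatives in $(x,x',t)$ are almost surely polynomially bounded in $1/r$, so the estimate extends off the nets. ∎

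## 4. One step of the two-point motion

Fix such an environment, a compact $\mathcal K\subset U$, and $M<\infty$.

**Proposition 8.** There are $\theta,\eta\in(0,\frac14)$, independent of $\mathcal K$ and $M$, and there is $r_0>0$, with the following property.

Let $X,X'$ solve the equation with drift $b^\ell$ and the same noise after a bounded stopping time $S$. Put $Z=X'-X$ and
$$r=|Z_S|,\qquad\tau=r^{p+\theta},\qquad\xi=Z_{S+\tau}-Z_S,\qquad\xi^*=\sup_{t\le\tau}|Z_{S+t}-Z_S|.$$
On the event $\{X_S\in\mathcal K,\ \mathcal M_S\le M,\ 0<r\le r_0,\ \ell\le r^2\}$,
$$(E_S(\xi^*)^q)^{1/q}\le C_{q,\varepsilon}\,r^{1+\theta/2-\varepsilon}\qquad\text{for all }q,\varepsilon,\tag{4.1}$$
$$|E_S\xi|\le Cr^{1+\theta+\eta},\tag{4.2}$$
$$|E_S\,\xi\xi^T-\tau D(Z_S)|\le Cr^{2+\theta+\eta}.\tag{4.3}$$
The constants do not depend on $\ell$, $S$ or the solutions.

Throughout the proof we shift $S$ to $0$ and condition on $\mathcal F_S$. We write $A\preceq A'$ if $A\le C_\varepsilon(r\lambda)^{-\varepsilon}A'$ with $\varepsilon$ arbitrarily small. If no scale $\lambda$ is involved, read $\lambda=1$. Note that $\tau r^{2h}=r^{2+\theta}$.

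### 4.1 Parameters, and averaging along paths

The number $\kappa_0=1+H(\gamma-1)=\frac12(1-Hp)$ is positive in both cases. In case (B) it equals $h/2$. Put $t_2=r^{(1-\theta)/H}$, and fix $\theta$ so small that
$$t_2\le\tau r^{3\theta},\qquad t_2^{H+c_0}\le r^{1+\theta},\qquad\tau^{\kappa_0}\le r^{3\theta}.\tag{4.4}$$
Take $\kappa$ from Lemma 7. Let $a>0$ be much smaller than all these constants, and put
$$a'=\sqrt a,\qquad t_1=r^{(1-2a)/H}.$$
Constants $c,C$ in exponents are independent of $a$. We choose $\eta\ll a$ last.

Call $[r^{1+a},r^{1-a}]$ the *band*, and $[r^{1+a'},r^{1-a'}]$ the *wide band*. Let $\chi(k)$ be the sum of the Littlewood–Paley multipliers over the band. By (1.2),
$$c_H\int(1-\cos k\cdot Z_0)\,|k|^{-1/H}\chi^2\,\Sigma\,dk=D(Z_0)+O(r^{2h+ca}).\tag{4.5}$$

**Lemma 9.** Assume (4.1). Let $g,g',R$ be as in Section 3, with $\lambda,\lambda'$ in the wide band. Let $X^1,X^2\in\{X,X'\}$, $t_2\le u\le\tau$ and $0\le w\le t_1$. Then
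$$E\big[g(X^1_u)\,g'(X^2_{u-w})\big]=(\Gamma_{w^{2H}}*R)(X_0^1-X_0^2)+O(r^{2\gamma+\kappa_1}),$$
where $\kappa_1>0$ is independent of $a$ for small $a$.

*Proof.* The $i$-th derivatives of $g$ and $g'$ are $O(r^{\gamma-i-Ca'})$. Those of $R$ are $O(r^{2\gamma-i-Ca'})$.

Put $s=u-t_2$, and freeze $\phi^1,\phi^2$ at time $s$. By (2.8) and (4.4), this costs $O(r^{2\gamma+\theta-Ca'})$.

Let $Y=B_u-B_{u-w}$. Given $\mathcal F_s$, the pair $(B_u,Y)$ is Gaussian with independent, identically correlated coordinates. The variances are comparable to $t_2^{2H}$ and $w^{2H}$, and the covariance is $O(wt_2^{2H-1}+w^{2H})$. So the correlation tends to zero. Given $\mathcal F_s$ and $Y$, the variable $B_u$ is therefore Gaussian with covariance $tI$, where $t\asymp r^{2-2\theta}$.

The frozen conditional expectation is thus the integral in Lemma 7, with $x-x'=X_s^1-X_s^2+Y$. By (2.1), (2.8) and (4.1), outside an event of probability $O(r^N)$ for every $N$, the point $x$ lies in a fixed compact subset of $U$ and $|x-x'|\le r^{1-\kappa}$. Hence the frozen expectation is
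$$E\,R(X^1_s-X^2_s+Y)+O(r^{2\gamma+\kappa}).$$
By (4.1), replacing $X_s^1-X_s^2$ by its initial value costs $O(r^{2\gamma+\theta/2-Ca'})$.

Finally, replace the memory term in $Y$ by an independent copy with the unconditional law that it has at a deterministic time. Then $Y$ has law $N(0,w^{2H}I)$. By (2.1), the change in $Y$ has $L^1$ norm at most
$$Ct_1t_2^{H-1}|\log r|\le r^{1+\theta(1/H-1)-Ca}.$$
Every error saves a power of $r$ that is independent of $a$. ∎

### 4.2 Proof of Proposition 8 in case (B)

Let $\sigma=\nabla\Phi^\ell$ and $\zeta=\Phi^\ell(X')-\Phi^\ell(X)$. Then $|\zeta|\asymp|Z|$, and
$$d\zeta=O(|\zeta|)\,dt+(\sigma(X')-\sigma(X))\,dB .$$
Let $n=\|\sup_{t\le\tau}|\zeta_t-\zeta_0|\|_q$. Burkholder's inequality gives $n\le C\tau^{1/2}(r+n)^\alpha+C\tau(r+n)$ for every $\alpha<h$. Since $\tau^{1/2}=r^{1-h+\theta/2}$, this forces $n\le r$ for small $r$, and then $n\preceq r^{1+\theta/2}$.

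Put $A=\sigma(X_0)$. We have $|\zeta_t-AZ_t|\le C|Z_t|(|X_t-X_0|+|Z_t|)^\alpha$. Consequently
$$Z_t-Z_0=\int_0^tA^{-1}(\sigma(X_u')-\sigma(X_u))\,dB_u+\mathrm{err}_t,\qquad\Big\|\sup_{t\le\tau}|\mathrm{err}_t|\Big\|_q\preceq r\tau^{h/2}\le r^{1+3\theta}.\tag{4.6}$$
This proves (4.1) and (4.2).

For (4.3) we expand $\sigma$. Drop the superscript $\ell$. For each fixed $x$,
$$\Delta\Phi_i=-2\nabla\Phi_i(x)\cdot b+\nabla\cdot F_x+O(1),\qquad|F_x(y)|\le C|y-x|^{2\alpha}.\tag{4.7}$$
In the antisymmetric case, take $F_x=-2(\mathbf k-\mathbf k(x))(\nabla\Phi_i-\nabla\Phi_i(x))$. In the gradient case, use $\nabla\cdot(e^{2(V-V(x))}\nabla\Phi_i)=O(1)$ together with
$$e^{2(V-V(x))}\nabla\Phi_i=\nabla\Phi_i+2(V-V(x))\nabla\Phi_i(x)+O(|\cdot-x|^{2\alpha}).$$

Let $\lambda$ be in the band, where the truncation at $\ell\le r^2$ has no effect. Define $(G_\lambda)_{ij}=-2\partial_j\Delta^{-1}(b_\lambda)_i$. Take the $\lambda$-block of (4.7), apply $\nabla\Delta^{-1}$, and evaluate at $x$. This gives
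$$\sigma_\lambda(x)=\sigma(x)G_\lambda(x)+O(\lambda^{2\alpha}+\lambda).$$

Let $G$ be the sum of the $G_\lambda$ over the band, and let $|x-x'|\le2r$. A block outside the band contributes $\preceq\lambda^h\min(1,r/\lambda)$ to $\sigma(x')-\sigma(x)$. Hence
$$\sigma(x')-\sigma(x)=\sigma(x)\big(G(x')-G(x)\big)+O(r^{h+ca}).$$
The integrand in (4.6) is therefore $G(X'_u)-G(X_u)$, up to an $L^2$ error $O(r^{h+ca})$.

For $u\ge t_2$, apply Lemma 9 with $w=0$ to each pair of blocks. The expectation of $(G(X'_u)-G(X_u))(G(X'_u)-G(X_u))^T$ is
$$8\int(1-\cos k\cdot Z_0)\,|k|^{-2}\chi^2\,\Sigma\,dk+O(r^{2h+\kappa_1-Ca}).$$
Times $u\le t_2$ are negligible by (4.4). Since $c_{1/2}=8$, Itô's isometry and (4.5) give (4.3). ∎

### 4.3 Proof of Proposition 8 in case (A)

Put $v_u^\lambda=b_\lambda(X_u')-b_\lambda(X_u)$, so that $Z_t-Z_s=\sum_{\lambda\ge\ell}\int_s^tv^\lambda_u\,du$.

**Step 1: increments.** Let $N$ be the least constant such that $\|Z_t-Z_s\|_q\le Nr^h|t-s|^{1/2}$ on $[0,\tau]$. It is finite by (2.4). Then $\|Z_u\|_q\le r(1+Nr^{\theta/2})$, so
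$$\|v_u^\lambda\|_q\preceq\lambda^\gamma\min\{1,(1+Nr^{\theta/2})\,r/\lambda\}.$$

Let $s=u-t_\lambda\ge0$. If $\lambda\le r$, replace $\phi_u$ by $E_s\phi_u$ and use (2.2) and (2.4). This gives
$$|E_sb_\lambda(X_u)|\preceq\lambda^{\gamma-1}t_\lambda^{1+\gamma H}\preceq\lambda^{2h-1},$$
and the same bound holds for $X'$.

If $\lambda>r$, compare $v_u^\lambda$ with $b_\lambda(E_s\phi_u+B_u+Z_s)-b_\lambda(E_s\phi_u+B_u)$. The conditional mean of the latter is $O(|Z_s|)$, by (2.2). The difference is
$$\preceq\lambda^{\gamma-1}|Z_u-Z_s|+\lambda^{\gamma-2}|Z_s|\,|\phi_u-E_s\phi_u|.$$
The conditional form of (2.4) now gives
$$\|E_sv_u^\lambda\|_q\preceq(1+N)(\lambda^{h-1}r^h+\lambda^{2h-2}r)\preceq(1+N)\lambda^{h-1}r^h .$$

Apply (2.3) with $l=t_\lambda$, and sum over $\lambda$. The sums converge because $\frac12<h<1$. Since $r^{h-1}\tau^{1/2}=r^{\theta/2}$, we obtain $N\preceq1+Nr^{\theta/2}$. Thus $N\preceq1$, and Kolmogorov's criterion gives (4.1).

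Put $\omega_\lambda=\min(\lambda/r,r/\lambda)^{\min(2h-1,\,1-h)}$. We have also shown that
$$\|E_{u-t_\lambda}v_u^\lambda\|_q\preceq\omega_\lambda r^{2h-1},\qquad\Big\|\int_s^tv_u^\lambda\,du\Big\|_q\preceq\omega_\lambda r^h(t-s)^{1/2}.\tag{4.8}$$
For $\lambda\le r$, these bounds hold for $b_\lambda(X_u)$ and $b_\lambda(X_u')$ separately.

**Step 2: reduction to the band.** Let $g$ be the sum of the $b_\lambda$ over the band. Put $v_u=g(X_u')-g(X_u)$ and $\bar\xi=\int_0^\tau v_u\,du$. By (4.8),
$$\|\xi-\bar\xi\|_2\preceq r^{1+\theta/2+ca}.$$
For the mean, use (4.8) when $u\ge t_\lambda$, and use $\|v^\lambda_u\|_q\preceq r\lambda^{\gamma-1}$ otherwise. Then
$$|E(\xi-\bar\xi)|\preceq\tau r^{2h-1+ca}+r\sum_\lambda(t_\lambda\wedge\tau)\lambda^{\gamma-1}\preceq r^{1+\theta+ca}+r\tau^{\kappa_0}.$$
By (4.4), it suffices to prove (4.2) and (4.3) for $\bar\xi$. Note that $t_\lambda\le t_1$ throughout the band.

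**Step 3: the covariance.** The matrix $E\bar\xi\bar\xi^T$ is twice the symmetric part of
$$\int_0^\tau\int_0^uE[v_uv_{u-w}^T]\,dw\,du.$$
By (4.8), the region $w>t_1$ contributes at most
$$\int_{t_1}^\tau\|E_{u-t_1}v_u\|_2\,\Big\|\int_0^{u-t_1}v_s\,ds\Big\|_2\,du\preceq\tau r^{2h+\theta/2}.$$
The region $w\le t_1$, $u\le t_2$ contributes at most $t_1t_2r^{2\gamma-Ca}\le\tau r^{2h+3\theta-Ca}$.

In the remaining region, Lemma 9 gives
$$E[v_uv_{u-w}^T]=2\int(1-\cos k\cdot Z_0)\,e^{-|k|^2w^{2H}/2}\chi^2\,\Sigma\,dk+O(r^{2\gamma+\kappa_1/2}).$$
The error integrates to $O(\tau r^{2h+\kappa_1/2-Ca})$. On the support of $\chi$ we have $|k|^2t_1^{2H}\ge cr^{-2a}$, so the $w$-integral of the main term can be extended to infinity at negligible cost. Since
$$4\int_0^\infty e^{-|k|^2w^{2H}/2}dw=c_H|k|^{-1/H},$$
equation (4.5) gives (4.3).

**Step 4: the mean.** By (4.8) and (4.4), times $u\le t_2$ contribute $\preceq r^ht_2^{1/2}\le r^{1+2\theta}$.

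Fix $u\ge t_2$ and put $s=u-t_1$. Write $b^\ell=b_<+\tilde g+b_>$, according as $\lambda$ lies below, in, or above the wide band. Define the $\mathcal F_s$-measurable vector
$$y=\phi_s+\int_s^ub_>(E_sX_t)\,dt.$$
Then
$$\pi:=\phi_u-y=\int_0^{t_1}\tilde g(X_{u-w})\,dw+\pi',\qquad\|\pi'\|_q\le Cr^{\gamma+1/H+ca'-Ca}.$$
Indeed, by (4.8) the part $b_<$ contributes $\preceq r^{h+ca'}t_1^{1/2}$ to $\pi'$. The part $b_>$ contributes at most $Ct_1^{1+H}\|\nabla b_>\|_\infty\preceq t_1^{1+H}r^{(1-a')(\gamma-1)}$. It follows also that $\|\pi\|_q\le Cr^{\gamma+1/H-Ca'}$.

Taylor's formula gives
$$g(X_u)=g(y+B_u)+\nabla g(X_u)\,\pi+O(\|\nabla^2g\|_\infty|\pi|^2).$$
The first term has negligible mean, by (2.2). Since $2\gamma-1+1/H=2h-1$, we get
$$E\,g(X_u)=\int_0^{t_1}E\big[\nabla g(X_u)\,\tilde g(X_{u-w})\big]dw+O\big(r^{2h-1+ca'-Ca}+r^{2h-1+\kappa_0/H-Ca'}\big).$$

Apply Lemma 9 with $X^1=X^2=X$. Up to $O(r^{2h-1+\kappa_1-Ca'})$, the integral equals a vector that does not depend on the solution or on its starting point. The same computation for $X'$ gives the same vector, so it cancels in $Ev_u$.

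Because $a'=\sqrt a$ and $a$ is small, we conclude that $|Ev_u|\le Cr^{2h-1+ca'}$. Integrating in $u$ proves (4.2). ∎

## 5. Proof of Theorem 1

For functions with $F(0)=0$, set
$$\|F\|_*=\sup_{\rho>0}\rho^{-p}\|F(\rho\,\cdot)\|_{C^{2,h}(\{1/3\le|z|\le3\})}.$$
At a point with $|z|=r$, the second-order Taylor remainder of $F(z+\xi)$ is at most $C\|F\|_*r^p(|\xi|/r)^{2+h}$, for every $\xi$. After decreasing $\eta$ and $r_0$, Proposition 8 therefore gives
$$\big|E_SF(Z_{S+\tau})-F(Z_S)-\tau\mathcal AF(Z_S)\big|\le\|F\|_*\,\tau r^\eta,\qquad E_S(\xi^*)^4\le\tau r^{4-p+\eta}.\tag{5.1}$$

Let $\mathcal K\subset U$ be a compact neighborhood of $x$. Let $T$ be the minimum of $M$, the exit time of $X$ from the interior of $\mathcal K$, and the first time that $\mathcal M\ge M$. For steps starting at times $S_k$ we write $r_k,\tau_k,\xi_k^*$. We allow ourselves to decrease $r_0$ further.

### 5.1 Uniqueness when $\Lambda\le0$

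**A strict supersolution.** We first find $F_0\asymp|z|^p$ with $\|F_0\|_*<\infty$ and
$$\mathcal AF_0\le-c|z|^{\eta/2}\quad\text{near }0.$$
If $\Lambda<0$, take $F_0=f$.

If $\Lambda=0$, let $s=p+\eta/2$. Then $\mathcal A(f^{s/p})$ is nonnegative and not identically zero. This forces $\Lambda_s>0$. Otherwise, for a suitable $c>0$, the function $cf_s-f^{s/p}$ would be a nonnegative supersolution with a zero. By the strong maximum principle it would vanish identically, giving $\mathcal A(f^{s/p})\le0$, a contradiction. Now take $F_0=f-\chi_0f_s$, where $\chi_0$ is a smooth cutoff to a small ball around $0$.

**Flattening at the origin.** Fix a smooth $\varphi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For small $\delta$, let $\psi(0)=0$ and $\psi'(y)=\varphi(\log y/\log\delta)$. Put $F=\psi(F_0)$.

Then $F\ge0$, and $\|F\|_*\le C$ uniformly in $\delta$. Also $F$ vanishes on a ball $\{|z|\le\delta'\}$, where $0<\delta'\to0$. We have $|y\psi''(y)|\le C/|\log\delta|$ and $\nabla F_0\cdot D\nabla F_0\le CF_0$. Moreover, $\psi'(F_0)=1$ unless $|z|\le C\delta^{1/p}$. Hence
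$$\mathcal AF+\|F\|_*|z|^\eta\le-c|z|^{\eta/2}+o_\delta(1)\qquad(0<|z|\le r_0),\tag{5.2}$$
uniformly in $z$, with $r_0$ independent of $\delta$.

**Summing the steps.** Let $X,X'$ be two solutions from $x$ with the same noise and filtration. Let $S_0$ be the first time that $|Z|\ge\delta'$. Let $S_{k+1}$ be the first time at or after $S_k+\tau_k$ that $|Z|\ge\delta'$.

Let $n$ be the first $k$ for which $S_k\ge T$ or $r_k>r_0$. Then $n$ is bounded, and $\sum_{k<n}\tau_k\le M+1$.

Whenever these times are finite, $F(Z_{S_0})=0$ and $F(Z_{S_{k+1}})=F(Z_{S_k+\tau_k})$. So the sum
$$\sum_{k<n}\big(F(Z_{S_k+\tau_k})-F(Z_{S_k})\big)$$
telescopes and is nonnegative. By (5.1) and (5.2),
$$E\sum_{k<n}\tau_kr_k^{\eta/2}\le o_\delta(1).$$

Let $T'$ be the minimum of $T$ and the first time that $|Z|\ge r_0$. Before $T'$ we have $|Z|\le\delta'$ outside the steps $k<n$. Therefore
$$E\sup_{t\le T'}|Z_t|^4\le\delta'^4+CE\sum_{k<n}\big(r_k^4+(\xi_k^*)^4\big)\le\delta'^4+CE\sum_{k<n}\tau_kr_k^{\eta/2}\longrightarrow0 .$$
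Thus $Z=0$ up to $T'$, and hence up to $T$. Now let $M\to\infty$ and $\mathcal K\uparrow U$.

Finally, apply this to two solutions sampled conditionally independently given $B$. As in [YW], it follows that every solution, stopped on leaving $U$, is the same adapted function of $B$. This proves part 1.

### 5.2 Separation when $\Lambda>0$

Now $\mathcal Af\ge c>0$. By (5.1), a step starting before $T$ with $r\le r_0$ increases the conditional mean of $f(Z)$ by at least $c\tau$. We restart the separation by tiny kicks whenever it becomes too small, and show that the kicks disappear in the limit.

**The kicked process.** Choose $p'>p$, with $p'<1$ in case (A) and $p'<2$ in case (B). Let $\ell=\delta^2$, and run $X,X'$ from $x$ with the smooth drift $b^\ell$ and the same noise.

Put $S_0=0$ and $Z_{0-}=0$. If $|Z_{S_k-}|<\delta$, move $X'$ at time $S_k$ so that $\Phi^\ell(X')$ jumps by $\pm K\delta e_1$, with an independent fair sign. Then set
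$$S_{k+1}=S_k+|Z_{S_k}|^{p+\theta}.$$
Stop kicking after $\lceil\delta^{-p'}\rceil$ kicks.

The maps $\Phi^\ell$ are uniformly bi-Lipschitz, and $f\asymp|z|^p$. So we can fix $K$ such that every kick results in $\delta\le|Z|\le3K\delta$ and increases $f(Z)$ by at least $\delta^p$.

In case (A) the kicks have total variation $O(\delta^{1-p'})$. In case (B) their running sum has supremum $O(\delta^{1-p'/2})$ in $L^2$. By Lemma 6, a subsequence converges as $\delta\to0$ to two solutions of (1.1) with the same noise.

**The lower bound.** Fix $\rho\le r_0$, and let $3K\delta\le\rho$. Let $n$ be the first $k$ for which $S_k\ge T$, or $r_k\ge\rho$, or the last allowed kick has been used. For $k<n$ we have $r_k\ge\delta$, so $n$ is bounded and Proposition 8 applies to each step.

Let $N$ be the number of kicks up to time $S_n$. Summing the increments of $f$ gives
$$c\,ES_n+\delta^pEN\le Ef(Z_{S_n}).$$
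On the other hand, $|Z_{S_n}|\le\rho+\max_{k<n}\xi_k^*$. Using $y^p\le\rho^p+\rho^{p-4}y^4$ and (5.1), we get
$$Ef(Z_{S_n})\le C\rho^p+C\rho^{p-4}E\sum_{k<n}(\xi_k^*)^4\le C\rho^p+C\rho^\eta ES_n .$$
For small $r_0$ the last term can be absorbed. So $ES_n\le C\rho^p$, and the kicks are exhausted by time $S_n$ with probability at most $C\delta^{p'-p}$. Hence
$$P\Big(\sup_{s\le t}|Z_s|<\rho\Big)\le\frac{C\rho^p}t+P(T\le t)+C\delta^{p'-p}.$$

The event on the left is open, so the bound passes to the limiting pair, with $\sup_\delta P(T\le t)$ in the middle term. By (2.8),
$$\limsup_{t\downarrow0}\ \sup_\delta P(T\le t)\le P(\mathcal M_0\ge M).$$
Take $\rho=\epsilon t^{1/p}$. Let $t\to0$, then $\epsilon\to0$, and then $M\to\infty$. This proves the lower bound in (1.3).

The probability that $Z=0$ on $[0,t]$ is nonincreasing in $t$, and we have just shown that it tends to $0$ as $t\downarrow0$. So it is zero for every $t>0$.

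**The upper bound.** Take any two solutions from $x$. Choose a smooth $F\ge0$ that vanishes on $\{|z|\le\rho/2\}$, equals $\rho^p$ on $\{|z|\ge\rho\}$, and has $\|F\|_*\le C$. Use the steps of Section 5.1, with $(\delta',r_0,T)$ replaced by $(\rho/2,\rho,T\wedge t)$. Their total length is at most $t+\rho^{p+\theta}$.

Suppose $|Z|$ exceeds $2\rho$ before $T\wedge t$. Then either some $\xi^*_k\ge\rho$ with $k<n$, or the telescoping sum equals $\rho^p$. By (5.1) and Markov's inequality, each event has probability at most $C(t\rho^{-p}+\rho^\theta)$. Taking $\rho$ to be a large multiple of $t^{1/p}$ completes the proof of (1.3).

**No strong solution.** If $H\le\frac12$, the law of $(X,B)$ is unique, by Section 2. A strong solution on $[0,t]$ would make $X$ and $X'$ the same function of $B$ on that interval. This is impossible. ∎

## 6. Proofs of Theorem 2 and Corollary 3

**Divergence-free fields.** Here $k^T\Sigma(k)=0$, so $\sum_i\partial_iD_{ij}=0$ and $\mathcal A=\frac12\nabla\cdot D\nabla$ in the weak sense.

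Test the equation for $f$ against $(1-f)_+$, cut off in a ball of radius $\delta$ around $0$. The cutoff error is $O(\delta^d\delta^{2h}\delta^{p-2})=O(\delta^d)$. Letting $\delta\to0$ gives
$$\Lambda\int(1-f)_+|z|^{-p}f\,dz=\frac12\int_{\{f<1\}}\nabla f\cdot D\nabla f\,dz>0 .$$

**Isotropic fields.** In polar coordinates,
$$D(z)=c\int_{S^{d-1}}|\omega\cdot z|^{2h}\,\Pi(\omega)\,d\omega.$$
On the sphere, $\int|\omega_1|^{2h+2}\big/\int|\omega_1|^{2h}=\frac{1+2h}{d+2h}$. Therefore
$$\operatorname{tr}D(z)=c'|z|^{2h},\qquad\frac{z\cdot D(z)z}{|z|^2\operatorname{tr}D(z)}=\frac{1+2h\wp}{d+2h}.$$
It follows that
$$\mathcal A|z|^p=\frac{pc'}2\Big(1-2h\,\frac{1+2h\wp}{d+2h}\Big)=\frac{pc'}2\cdot\frac{d-4h^2\wp}{d+2h}.$$
So $f=|z|^p$, and $\Lambda$ has the sign of $d-4h^2\wp$.

**Gaussian fields are admissible.** Take a nonzero real radial $\varphi\in C_c^\infty$ and a large even $m$. Let $\beta_0$ be Gaussian with
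$$\Sigma_0(k)=\Pi(k/|k|)\int_{1/3}^1s^{d+2\gamma}\,|sk|^{2m}\,\hat\varphi(sk)^2\,\frac{ds}s .$$
Its covariance is compactly supported, because $|k|^{2m}\Pi(k/|k|)$ is a polynomial. It is smooth and nondegenerate, and it equals $\Delta^{m/2}J$ for a smooth stationary Gaussian $J$. After normalizing $\varphi$, we get $\Sigma=|k|^{-d-2\gamma}\Pi$.

The spectral density of $\sum_{n\ge0}\beta_n$ differs from $\Sigma\mathbf 1_{|k|\ge1}$ by a bounded, rapidly decreasing scalar multiple of $\Pi$. Adding an independent smooth Gaussian field to each of the two fields makes their laws equal. They can therefore be coupled to differ by a smooth field. This proves Theorem 2. ∎

**Corollary 3, part 1.** In [ABK] the drift is the divergence of a sum of independent antisymmetric fields $\mathbf j_n$, $n\in\mathbb Z$, with the law of $3^{hn}\mathbf j_0(3^{-n}\cdot)$. The field $\mathbf j_0$ is centered and stationary with finite range (J1), and its local $C^{1,1}$ norm has Gaussian tails (J2).

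Take $\beta_n=\nabla\cdot\mathbf j_{-n}$, $\gamma=h-1$ and $m=1$. The remaining scales sum to a locally Lipschitz drift. The covariance of $\beta_0(0)$ is a multiple of $I$ by cubic symmetry (J3), and is nonzero by (J4). Changing the molecular diffusivity amounts to a time change and a multiplication of $b$ by a constant. After cutting off the stream matrix we are in case (B), and Theorems 1 and 2 apply.

**Part 2.** Choose $\gamma$ with
$$\max\Big(\alpha,\frac12-\frac1{2H}\Big)<\gamma<1-\frac1{2H}.$$
Take a typical sample of the Gaussian field with $\wp=0$, and cut off its stream matrix outside the unit ball. Then apply case (A).

**Part 3.** Take the field of part 2 with $H=\frac12$ and $h>\alpha$. In a small ball inside $U$, solve $\mathcal L^\ell\Theta^\ell=0$ with $\Theta^\ell=\mathrm{id}$ on the boundary. By scaling and Schauder estimates [GT, Theorems 8.33–8.34], these maps are as close to the identity in $C^1$ as desired. They converge in $C^1$ to a map $\Theta\in C^{1,\alpha}$.

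Itô's formula passes to the limit in law. So, until $X$ leaves the ball, $Y=\Theta(X)$ solves
$$dY=\sigma(Y)\,dB,\qquad\sigma=\nabla\Theta\circ\Theta^{-1}.$$
Interpolate $\sigma$ to $I$ outside a smaller ball. The resulting equation is unique in law jointly with $B$, also up to exit times. It has two solutions with the same noise that separate immediately. Hence it has no strong solution. ∎
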